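\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\titleformat{\section}[runin]{\normalfont\bfseries}{\thesection}{1em}{}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\FT}{FT}
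\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Frob}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sym}{Sym}

\title{Convolution of Springer sheaves on $\GL_n$ and mixed Hodge polynomials of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the weight filtration on the intersection cohomology of generic $\GL_n$ character varieties of a punctured sphere, that is, on generic stalks of multiplicative convolutions of Springer sheaves. This proves the conjecture of Hausel, Letellier and Rodriguez-Villegas on mixed Hodge polynomials in genus zero, for every rank and every number of punctures, together with Letellier's extension of it. We also prove the purity conjecture in genus zero: the additive convolution on the Lie algebra is the pure part of the multiplicative one.
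\end{abstract}

\section{Basic notations.}
Let $G=\GL_n$, let $T$ be its diagonal torus, and fix $k\geq 1$. Put $I=\{1,\dots,k\}\times\{1,\dots,n\}$. The group $\SG=S_n^k$ acts on $I$, preserving the rows $\{i\}\times\{1,\dots,n\}$. A subset $b\subset I$ is \emph{balanced} if it meets all rows in the same number $n_b$ of elements, and is \emph{proper} if moreover $0<n_b<n$. A tuple indexed by $I$ is \emph{regular} if the entries within each row are distinct. For an additive tuple $\xi$ we write $\xi_b=\sum_{\alpha\in b}\xi_\alpha$.

Cohomology has coefficients in $\Q$ over $\C$, and in $\Ql$ over finite fields. For sheaves and weights on stacks we use \cite{BBD}, \cite{LO}, \cite{Sun}. Cohomology is called \emph{pure} if its degree $i$ part has weight $i$ for all $i$.

We use symmetric functions in $k$ sets of variables $X_1,\dots,X_k$, with the Hall pairing $\langle\ ,\ \rangle$. The Frobenius characteristic of a representation of $\SG$ is denoted $\Fr$, and $p_w$ is the product of power sums attached to $w\in\SG$. Put $\Log=\sum_{m\geq1}\frac{\mu(m)}{m}\,\Psi_m\circ\log$, where $\Psi_m$ raises all variables, including $q$ and $t$, to the $m$th power. Let $\tilde H_\lambda$ be the modified Macdonald polynomials, let $a,l$ be the arm and leg lengths of a box, and set
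\[
\Omega=\sum_\lambda\frac{\prod_{i=1}^k\tilde H_\lambda(X_i;q,t)}{\prod_{\square\in\lambda}(q^{a+1}-t^{l})(q^{a}-t^{l+1})}.
\]
We write $\HH$ for the part of $(q-1)(1-t)\Log\Omega$ of degree $n$ in each $X_i$.

\section{Introduction.}
Equivariant sheaves on $G$ can be convolved using multiplication, and those on $\mathfrak{gl}_n$ using addition. Bezrukavnikov and Tolmachov \cite{BT} computed the additive exterior powers of a parabolic Springer sheaf, as a linear model for the multiplicative ones. Here we consider convolutions of arbitrary Springer sheaves on the group, and determine how much of their generic stalks the linear model sees.

Call $\sigma\in(\C^\times)^I$ \emph{generic} if $\prod_I\sigma_\alpha=1$ and $\prod_b\sigma_\alpha\neq1$ for every proper balanced $b$. Let $\cC=(C_1,\dots,C_k)$ be conjugacy classes in $G(\C)$ whose eigenvalues form a generic tuple. For example, $C_2,\dots,C_k$ may be unipotent and $C_1$ a unipotent class multiplied by a primitive $n$th root of unity. The stalk of $\IC(\overline C_1)\star\dots\star\IC(\overline C_k)$ at $1$ is the compactly supported intersection cohomology of a variety with a free action of $\PGL_n$. The quotient is the character variety
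\[
M_\cC=\{(g_i)\in\overline C_1\times\dots\times\overline C_k:\ g_1\cdots g_k=1\}/\PGL_n.
\]
If nonempty, it has dimension $2N_\cC=\sum\dim C_i-2n^2+2$. Let $s_\cC$ be the product, over all $i$ and all eigenvalues of $C_i$, of the Schur functions $s_{\tau'}(X_i)$, where $\tau$ is the Jordan type at that eigenvalue and $\tau'$ is its transpose. Our main result is the following.

\begin{theorem}\label{thm:main}
The cohomology $IH^\bullet_c(M_\cC)$ lies in even degrees, is of Hodge--Tate type, and
\[
\sum_{a,e}\dim\gr^W_{2(N_\cC+a-e)}IH_c^{2(N_\cC+a)}(M_\cC)\;q^at^e=\langle\HH,s_\cC\rangle .
\]
In particular, the coefficients of $\HH$ in the Schur basis lie in $\mathbb{N}[q,t]$.
\end{theorem}

For semisimple classes this is the genus zero case of \cite[Conjecture 1.2.1]{HLRV}, written in the variables $q=w^2$, $t=z^2$. For general classes it was conjectured in \cite{Let}.

The theorem comes from a geometric description of the weight filtration. Let $\sigma$ be generic and regular, and write $M_\sigma$ for the corresponding character variety. It is smooth of dimension $2N$, where
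\[
N=kn(n-1)/2-n^2+1.
\]
Choose $\xi\in\C^I$ with $\sigma_\alpha=\exp(-2\pi i\xi_\alpha)$ and $d:=\xi_I\geq0$. The Riemann--Hilbert correspondence identifies $M_\sigma$ analytically with the space of logarithmic connections $(E,\nabla)$ on $\PP^1$ whose residues have eigenvalues $\xi$. Here $\deg E=-d$. Let $U_\xi$ be the open subset on which $H^0(E(-1))=0$.

\begin{theorem}\label{thm:weights}
For all $i$, restriction is an isomorphism
\[
W_{2i+2d}H^{2i}(M_\sigma)\xrightarrow{\ \sim\ }H^{2i}(U_\xi).
\]
\end{theorem}

For $d=0$ the bundle $E$ is trivial, and $U_\xi$ is the space of solutions of $R_1+\dots+R_k=0$ in prescribed adjoint orbits, modulo conjugation. Thus the additive convolution is the pure part of the multiplicative one. This is the purity conjecture of \cite{Hau}, \cite{HLRV}. Its numerical form, for all semisimple classes, is the case $t=0$ of Theorem \ref{thm:main}.

Two specializations of Theorem \ref{thm:main} were known. At $t=q^{-1}$ it gives the $E$-polynomial, computed in \cite{HLRV}, \cite{Let}. At $t=1$ it gives the Poincar\'e polynomial, computed by Mellit \cite{Mel} following Schiffmann \cite{Sch}, and by Ballandras \cite{Bal} for class closures. Mellit also proved that $\HH$ is a polynomial \cite{Mel2}. Surjectivity in Theorem \ref{thm:weights} for $d=0$ follows from \cite{MN}. The identity $P=W$ \cite{HMMS} matches the weight filtration with a perverse filtration but computes neither, and we do not use it. To our knowledge, the two-variable formula and the purity conjecture were previously known only in special cases. Our method does not cover surfaces of positive genus.

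The proof has three steps. First we show that $H^\bullet(U_\xi)$ is pure, so that a point count of Mellit identifies its Betti numbers with partial sums of the coefficients of $\HH$. Next we observe that $H^1(E(-1))$ is a vector bundle of rank $d$ on $U_\xi$, which makes the map in Theorem \ref{thm:weights} surjective. Finally, the $E$-polynomial forces all the resulting inequalities to be equalities. The first step follows the pattern of \cite{BT}: apply the Fourier transform, reduce to smaller rank away from the nilpotent locus, and exclude unwanted constituents supported there. Its outcome resembles the cohomological integrality theorem of \cite{DM}, \cite{Dav}.

\section{Logarithmic connections.}
Fix distinct points $p_1,\dots,p_k\in\PP^1(\Q)$ with sum $D$, and an integer $d\geq0$. Let $\cB$ be the stack of bundles $E$ on $\PP^1$ of rank $n$ and degree $-d$ with $H^0(E(-1))=0$, equipped with a full flag in each fiber $E_{p_i}$. It is smooth and of finite type. The graded pieces of the flags form line bundles $L_\alpha$, $\alpha\in I$. Put
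\[
\Xi=\{(z,\xi)\in\A^1\times\A^I:\ \xi_I=zd\}.
\]
Let $\Xi^\circ\subset\Xi$ be the open subset where $\xi_b\neq ze$ for all proper balanced $b$ and all integers $0\leq e\leq d$.

Let $\cU\to\Xi$ be the stack of points of $\cB$ with a $z$-connection $\nabla:E\to E\otimes\omega(D)$ whose residues preserve the flags and act on $L_\alpha$ by $\xi_\alpha$. Thus $z=1$ gives connections and $z=0$ gives Higgs fields.

Over $\Xi^\circ$, all endomorphisms of objects of $\cU$ are scalar. Indeed, the image of a nonzero noninvertible endomorphism is both a subsheaf and a quotient of $E$. Its degree is therefore $-e$ with $0\leq e\leq d$, and the residue theorem gives $\xi_b=ze$ for a proper balanced $b$. Trivializing one of the $L_\alpha$, we get $\cU|_{\Xi^\circ}=U\times B\Gm$. The map $f:U\to\Xi^\circ$ is smooth of relative dimension $2N$, since the obstruction space is dual to the space of traceless endomorphisms.

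Let $\cE$ be the universal bundle on $\PP^1\times U$. The \emph{tautological classes} are
\[
x_\alpha=c_1(L_\alpha)\in H^2(U),\qquad \kappa_j=\int_{\PP^1}\ch_{j+1}(\cE)\in H^{2j}(U)\quad(j\geq1).
\]
We normalize them by a formal twist of $\cE$ by a rational power of a line bundle on $U$, so that the $x_\alpha$ in each row sum to zero. Over the regular locus the flags are orderings of the eigenlines of the residues. So $\SG$ acts on that part of the family, permuting the $x_\alpha$ and fixing the $\kappa_j$.

\begin{proposition}\label{prop:dR}
\begin{enumerate}
\item[(a)] The sheaves $R^if_*\Q$ on $\Xi^\circ_\C$ are constant and commute with base change. The cohomology ring $H_d^\bullet$ of a fiber is generated by the tautological classes. Hence $\SG$ acts on it, permuting the $x_\alpha$ and fixing the $\kappa_j$.
\item[(b)] We have $\displaystyle\sum_{d\geq0}\sum_a\Fr\bigl(H_d^{2(N-a)}\otimes\sgn\bigr)\,q^at^d=\frac{\HH}{1-t}$.
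\end{enumerate}
\end{proposition}

The proof occupies the next four sections, where we work over a finite field of large characteristic with a fixed nontrivial additive character $\chi$.

\section{Fourier-Deligne transform.}
Let $\Theta$ be the stack of points of $\cB$ together with an endomorphism $\theta$ preserving the flags. Let $y_\alpha$ be the eigenvalue of $\theta$ on $L_\alpha$. The eigenvalues of $\theta$ on the $d$-dimensional space $H^1(E(-1))$ form a point of $\Sym^d\A^1$; the multiplicity of an eigenvalue is minus the degree of its generalized eigenbundle. Adding scalars to $\theta$ gives $\Theta=\Theta'\times\A^1$, where $\Theta'$ is defined by $y_{(1,1)}=0$.

A \emph{decomposition} $\pi$ is a partition of $I$ into nonempty balanced blocks $b$, together with integers $d_b\geq0$ of sum $d$. Let $A_\pi\subset\A^I\times\Sym^d\A^1$ consist of the pairs $(y,\sum d_b[c_b])$ with $y|_b=c_b$ constant on each block and $y_{(1,1)}=0$. If $\pi$ has $r$ blocks, this is an affine space of dimension $r-1$. The union $Y$ of all $A_\pi$ is stratified by the open parts $Y_\pi\subset A_\pi$ on which the $c_b$ are distinct. The decomposition with one block gives the origin. Taking eigenvalues defines a map $\nu:\Theta'\to Y$, and we put
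\[
\cK=\nu_!\Ql .
\]
This complex is bounded above, has constructible cohomology, and has weights $\leq0$.

By the Atiyah--Weil criterion in its parabolic form (see \cite{CB}), the obstruction to a $z$-connection with eigenvalues $\xi$ is the linear form
\begin{equation}\label{eq:obs}
\theta\mapsto\sum_\alpha\xi_\alpha y_\alpha-z\tr\bigl(\theta,H^1(E(-1))\bigr).
\end{equation}
This pairing defines a finite map $\iota:Y\to\Xi^*$. It embeds $A_\pi$ as a linear subspace, with annihilator $\{\xi_b=zd_b\text{ for all }b\}$. Write $\FT$ for the Fourier-Deligne transform, taken without a shift.

\begin{lemma}\label{lem:FT}
The direct image with compact support of $\Ql$ under $\cU\to\Xi$ is $\FT(\iota_*\cK)[2m](m)$ for some integer $m$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the sheaf of endomorphisms of $E$ preserving the flags. Choose an effective divisor $Z$, disjoint from $D$, with $H^1(\mathcal F(Z))=0$ everywhere on $\cB$. Then $V^0=H^0(\mathcal F(Z))$ and $V^1=\mathcal F(Z)|_Z$ are vector bundles on $\cB$, and $\Theta=\ker(V^0\to V^1)$.

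Let $\mathcal A$ be the vector bundle of pairs consisting of $(z,\xi)\in\Xi$ and a jet along $Z$ of a $z$-connection. By Serre duality, $\mathcal A$ is an extension of $\Xi$ by $V^{1*}$. Also by Serre duality, a jet extends to a point of $\cU$ in at most one way, and the obstruction is a linear map $o:\mathcal A\to V^{0*}$. So $\cU=\ker o$. The transpose $o^t:V^0\to\mathcal A^*$ lifts $V^0\to V^1$, and on $\Theta$ it is given by \eqref{eq:obs}.

Up to shifts of the form $[2m](m)$, the fiberwise Fourier transform takes $o^t_!\Ql$ to the constant sheaf on $\ker o$, and takes restriction to $\Xi^*\subset\mathcal A^*$ to direct image along $\mathcal A\to\Xi\times\cB$. Since the preimage of $\Xi^*$ under $o^t$ is $\Theta=\Theta'\times\A^1$, the lemma follows by taking the direct image along $\cB$.
\end{proof}

Over $Y_\pi$ the map $\nu$ is a trivial family, since we may add a scalar to $\theta$ on each generalized eigenbundle. Hence, geometrically, the simple constituents of the perverse cohomology sheaves $\pH^i(\cK)$ are shifted constant sheaves on the spaces $A_\pi$. If $\pi$ has more than one block, the Fourier transform of such a constituent vanishes on $\Xi^\circ$. Therefore:
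\begin{quote}
$(*)$\quad The sheaves $R^if_!\Ql$ are lisse on $\Xi^\circ$. Up to the shift in Lemma \ref{lem:FT}, the compactly supported cohomology of a fiber of $\cU|_{\Xi^\circ}$ is the multiplicity space of the origin in $\bigoplus_i\pH^i(\cK)$.
\end{quote}
Here the multiplicity space is the exact functor given by the stalk of the Fourier transform at a point of $\Xi^\circ$.

\begin{proposition}\label{prop:pure}
The sheaf $\pH^i(\cK)$ is pure of weight $i$ for every $i$.
\end{proposition}

Let us deduce Proposition \ref{prop:dR}(a) from this. By $(*)$, the fibers of $f$ have pure compactly supported cohomology. By spreading out and Poincar\'e duality, the sheaves $R^if_*\Q$ on $\Xi^\circ_\C$ are local systems compatible with base change, and the fibers over rational points have pure cohomology.

Take a regular rational point with $z=0$. The fiber is open in the smooth moduli space of all parabolic Higgs bundles of degree $-d$ with full flags and eigenvalues $\xi$; these are all irreducible, hence stable. By the parabolic version \cite{LL} of Markman's theorem \cite{Mar}, the pure part $\bigoplus W_iH^i$ of the cohomology of that moduli space is generated by the K\"unneth components of the Chern classes of $\cE$ and by the classes $c_1(L_\alpha)$. The pure part surjects onto the pure part of any open subset. So the tautological classes generate the cohomology of this fiber. As they are global sections of the local systems, they generate the cohomology of every fiber, and the local systems are constant. By spreading out, the same holds in large characteristic.

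\section{Nilpotent endomorphisms.}
We begin the proof of Proposition \ref{prop:pure} with the stalk at the origin. The stratification below is a variant of those in \cite{Sch}, \cite{MS}.

\begin{lemma}\label{lem:nilp}
The compactly supported cohomology of $\nu^{-1}(0)$, the stack of nilpotent $\theta$, is pure.
\end{lemma}

\begin{proof}
Regard bundles with flags as bundles on the root stack $\mathbb X$ of $\PP^1$ of order $n$ along $D$. Coherent sheaves on $\mathbb X$ have no $\operatorname{Ext}^2$. Put $G_j=\ker\theta^j/\ker\theta^{j-1}$. These are bundles, and $\theta$ induces a chain of injections
\[
G_1\hookleftarrow G_2\hookleftarrow G_3\hookleftarrow\cdots
\]
Since $\theta$ is nilpotent, $H^0(E(-1))=0$ if and only if $H^0(G_1(-1))=0$; here we mean the underlying bundles on $\PP^1$. Fixing the classes of the $G_j$ in the Grothendieck group gives a finite stratification. It suffices to treat one stratum.

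Put $E'=E/G_1$, with its induced endomorphism $\theta'$, and let $J\simeq E'/G_2$ be the image of $\theta'$. Given $(E',\theta')$ and $G_2\hookrightarrow G_1$, a choice of $(E,\theta)$ is the same as an extension of $E'$ by $G_1$, together with an identification of its restriction to $J\subset E'$ with the pushout of $0\to G_2\to E'\to J\to0$. As $\operatorname{Ext}^2$ vanishes, these choices form a torsor under the vector bundle stack of extensions of $E'/J$ by $G_1$. By induction, the stratum is an iterated torsor of this kind over the stack $\mathcal Q$ of chains with $H^0(G_1(-1))=0$. It remains to show that $H_c^\bullet(\mathcal Q)$ is pure.

The stack $\mathcal Q$ is smooth, being open in a stack of flags of coherent sheaves on $\mathbb X$. Sending a chain to the bundle on $\PP^1$ underlying $G_1$ gives a proper representable map to a stack with finitely many points. Let $V=\bigoplus\cO(a_j)$ be one of these points. Its versal deformation space $H^1(\mathcal End\,V)$ is contracted by the subgroup $\Gm\subset\Aut V$ acting on $\cO(a_j)$ with weight $a_j$. The pullback of $\mathcal Q$ to this space is smooth, and by contraction it has the same cohomology as its proper central fiber $\mathcal Q_V$. So $H^\bullet(\mathcal Q_V)$ is pure. Since $\Aut V$ is connected, $H_c^\bullet(\mathcal Q_V/\Aut V)$ is pure as well, and these quotients stratify $\mathcal Q$.
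\end{proof}

\section{Constituents at the origin.}
We now prove Proposition \ref{prop:pure} by induction on $n$. For $n=1$ the space $Y$ is a point and Lemma \ref{lem:nilp} applies.

Let $\pi$ have more than one block. Near a point of $Y_\pi$, the eigenvalues belonging to different blocks stay distinct. Splitting $E$ accordingly identifies $\Theta$, locally over the space of eigenvalues, with the product $\prod_b\Theta_b$ of the analogous stacks of rank $n_b$ and degree $-d_b$. By induction, $\pH^i(\cK)$ is pure of weight $i$ on $Y\setminus\{0\}$. So there are exact sequences
\[
0\to S_i\to\pH^i(\cK)\to P_i\to0,
\]
where $S_i$ is supported at the origin and has weights $<i$, while $P_i$ is pure of weight $i$. By semisimplicity of pure perverse sheaves,
\[
P_i=\bigoplus_\pi P_{\pi,i}\otimes\Ql{}_{,A_\pi}[\dim A_\pi]
\]
for some vector spaces $P_{\pi,i}$. We must show that $S=\bigoplus_iS_i$ is zero.

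Choose integers $m_\alpha$ with $m_I=0$ and $m_b\neq0$ for every proper balanced $b$. The class $x=c_1(\bigotimes L_\alpha^{m_\alpha})$ on $\cB$ gives a morphism $\cK\to\cK[2](1)$. So it acts on $S$ and on each $P_\pi=\bigoplus_iP_{\pi,i}$.

\emph{The action on $S$ is nilpotent.} By $(*)$, $S$ embeds in the compactly supported cohomology of a fiber of $\cU|_{\Xi^\circ}$. Since $m_I=0$, the class $x$ comes from the corresponding fiber of $U$, whose cohomology is finite-dimensional.

\emph{The action on $P_\pi$ is surjective if $\dim A_\pi>0$.} Choose a block $b$ of $\pi$. The stack $\Theta_b$ has a factor $B\Gm$, formed by scalar automorphisms. So near a point of $Y_\pi$ we have
\[
\cK\simeq\cK'\otimes H_c^\bullet(B\Gm),\qquad x=x'+m_bu,
\]
where $\cK'$ is bounded above, $x'$ acts on $\cK'$, and $u$ generates $H^2(B\Gm)$. The operator $u$ on $H^\bullet_c(B\Gm)$ has a right inverse $v$ of degree $-2$. Then $xv=m_b+x'v$ is invertible on $\bigoplus_i\pH^i(\cK)$, because $x'v$ is locally nilpotent. The claim follows.

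Now filter $\cK$ by its perverse truncations, refined by the subobjects $S_i$, and consider the spectral sequence computing the stalk at the origin. It commutes with $x$. Its first page consists of the spaces $S_i$, in degree $i$, and $P_{\pi,i}$, in degree $i-\dim A_\pi$. On the latter the weight equals the degree.

No differential starts at $S_i$, or at $P_{\pi,i}$ with $\dim A_\pi=0$, since the lower steps of the filtration have stalks in degrees $\leq i$. No differential connects two of the spaces $P_{\pi,i}$, by weights. Thus $P_{\pi,i}$ survives intact until the one page on which it can map to a quotient of $S_{i-\dim A_\pi+1}$, and this page depends only on $\dim A_\pi$.

By Lemma \ref{lem:nilp} the limit is pure, so all of $S$ is hit. Hence $S$ has a finite $x$-stable filtration whose graded pieces are quotients of sums of $P_\pi$ with $\dim A_\pi>0$. So $x$ is both surjective and nilpotent on $S$, and $S=0$. This proves Propositions \ref{prop:pure} and \ref{prop:dR}(a).

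\section{Counting points.}
We turn to Proposition \ref{prop:dR}(b). The computation is modelled on those for quiver varieties in \cite{HLRV}. Its input is the following result.

\begin{theorem}[Mellit \cite{Mel}]\label{thm:mellit}
Consider bundles $E$ on $\PP^1_{\Fq}$ with $H^0(E(-1))=0$, equipped with a nilpotent endomorphism $\theta$ and a $\theta$-stable partial flag at each $p_i$. Weight such an object by $t^{-\deg E}/|\Aut|$ times the monomial in $X_1,\dots,X_k$ recording the types of the flags. The sum of these weights is $\Omega$.
\end{theorem}

Let $\Omega_{n,d}$ be the coefficient of $t^d$ in the part of $\Omega$ of degree $n$. The generating function of $\theta$-stable flags in a fiber is the Frobenius characteristic of the cohomology of the Springer fiber. So Theorem \ref{thm:mellit} says that
\begin{equation}\label{eq:green}
\langle\Omega_{n,d},p_w\rangle=\sum_{(E,\theta)}\frac{\prod_iQ_{w_i}(\theta(p_i))}{|\Aut(E,\theta)|},
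\end{equation}
where $Q_{w_i}$ is a Green function, $E$ has rank $n$ and degree $-d$, and $\theta$ is nilpotent. Here and below, $H^0(E(-1))=0$.

Fix $w\in\SG$ and a large $q$. Choose a regular point $(1,\xi)\in\Xi^\circ$ on which Frobenius acts by $w$. It defines regular semisimple orbits $O_i\subset\mathfrak{gl}_n(\Fq)$, and an $\Fq$-form $U'$ of the fiber of $f$, classifying connections with residues in these orbits. The action of Frobenius on the tautological classes gives
\begin{equation}\label{eq:count1}
|U'(\Fq)|=q^N\sum_a\tr\bigl(w,H_d^{2(N-a)}\bigr)\,q^a.
\end{equation}

Connections on $E$ with given residues $R_i$ exist if and only if
\[
\sum_i\tr(R_i\theta(p_i))=\tr(\theta,H^1(E(-1)))\quad\text{for all }\theta\in\End E.
\]
In that case they form a torsor under $H^1(\mathcal End\,E)^*$. By Riemann--Roch,
\[
\frac{|U'(\Fq)|}{q-1}=q^{-n^2}\sum_{(E,\theta)}\frac{\chi\bigl(-\tr(\theta,H^1(E(-1)))\bigr)}{|\Aut(E,\theta)|}\prod_i\sum_{R\in O_i}\chi\bigl(\tr R\theta(p_i)\bigr),
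\]
where $\theta$ is now arbitrary. By Springer's formula \cite{Kaz}, \cite{Let2}, the inner sum equals
\[
\sgn(w_i)\,q^{n(n-1)/2}\sum_y\chi\Bigl(\sum_j\xi_{(i,j)}y_j\Bigr)Q_{y,w_i}.
\]
Here $y$ runs over the orderings of the eigenvalues of $\theta$ on which Frobenius acts by $w_i$. The factor $Q_{y,w_i}$ is the Green function of the centralizer of $y$ attached to $w_i$, evaluated at the nilpotent part of $\theta(p_i)$.

A choice of $(E,\theta)$ and of orderings at all $k$ points determines a $w$-invariant decomposition $\pi$. It also determines an injective map $b\mapsto c_b$ from blocks to eigenvalues, intertwining $w$ with Frobenius. An orbit of blocks of length $m$ corresponds to a generalized eigenbundle defined over $\mathbb F_{q^m}$. Applying \eqref{eq:green} to each of these gives
\[
|U'(\Fq)|=(q-1)\sgn(w)\,q^{N-1}\sum_\pi\Omega_\pi\sum_c\chi\Bigl(\sum_bc_b(\xi_b-d_b)\Bigr),
\]
where $\Omega_\pi$ is the product, over orbits of blocks, of $\langle\Omega_{n_b,d_b},p_{w^m|b}\rangle$ evaluated at $q^m$.

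To compute the sum over $c$, remove the injectivity condition by M\"obius inversion on the lattice of $w$-invariant partitions of the set of blocks. Since $(1,\xi)\in\Xi^\circ$, every partition with at least two parts gives a nontrivial character of an $\Fq$-vector space, and contributes zero. The sum is therefore $q$ times the M\"obius number of this lattice. By \cite{Han}, that number is $\mu(m)(-m)^{s-1}(s-1)!$ if the blocks form $s$ orbits of the same length $m$, and is zero otherwise.

The sum of $\Omega_\pi$ over all $\pi$ with $s$ orbits of length $m$ is the coefficient of $t^d$ in
\[
\frac{1}{s!\,m^s}\bigl\langle(\Psi_m\Omega-1)^s,p_w\bigr\rangle .
\]
Indeed, the pairing distributes the cycles of $w$ among $s$ ordered orbits, and $\Psi_m$ contributes a factor $m$ for each cycle. This factor counts the ways of aligning the cycle with the blocks, and we divide by the rotations and the permutations of the orbits. Multiplying by the M\"obius number gives the coefficient $\mu(m)(-1)^{s-1}/(ms)$, which is exactly the one occurring in $\Log$. So $|U'(\Fq)|$ is the coefficient of $t^d$ in
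\[
\sgn(w)\,q^N(q-1)\langle\Log\Omega,p_w\rangle .
\]
This holds for infinitely many $q$, and comparison with \eqref{eq:count1} proves Proposition \ref{prop:dR}(b).

\section{Weight estimate.}\label{sec:weight}
We return to $\C$ and fix a generic regular $\sigma$. For each $d\geq0$ there is a logarithm $\xi$ of $\sigma$ with $\xi_I=d$. The open subset $U_\xi\subset M_\sigma$ is the fiber of $f$ over $(1,\xi)$, and the tautological classes are defined on all of $M_\sigma$.

Our connections are irreducible, so consecutive degrees in the splitting $E=\bigoplus\cO(a_j)$ differ by at most $k$. Hence $U_\xi=M_\sigma$ for large $d$. In particular, $H^\bullet(M_\sigma)$ is generated by the tautological classes and lies in even degrees.

The next lemma adapts an argument of Shende \cite{She}.

\begin{lemma}\label{lem:wt}
On $M_\sigma$ we have $x_\alpha\in W_2$ and $\kappa_j\in W_{2j+2}$. Changing $\xi$ changes $\kappa_j$ by a linear combination of the $x_\alpha^j$.
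\end{lemma}

\begin{proof}
The eigenlines $L_\alpha$ of the local monodromies are algebraic line bundles on $M_\sigma$, which gives the first claim.

Let $\Sigma$ be a finite simplicial model of the sphere with $k$ discs removed. Glue a copy of the nerve $BT$ to its $i$th boundary circle, along the loop given by the $i$th row of $\sigma$. We obtain a simplicial scheme $K$. On $\Sigma\times M_\sigma$ we have the universal local system. On the $i$th copy of $BT\times M_\sigma$ we have the bundle $\bigoplus_j\epsilon_j\boxtimes L_{(i,j)}$, where the $\epsilon_j$ are the coordinate characters of $T$. These glue to an algebraic vector bundle on $K\times M_\sigma$, whose class $\ch_{j+1}$ lies in $W_{2j+2}$.

A choice of $\xi$ contracts the boundary loops inside $BT$. It therefore gives a continuous map $\PP^1\to K$, under which our bundle pulls back to $\cE$. So $\kappa_j$ is the slant product of $\ch_{j+1}$ with a class in $H_2(K)$. Since $H^2(K)$ has nonnegative weights, $\kappa_j\in W_{2j+2}$. Changing $\xi$ changes this homology class by classes from the copies of $H_2(BT)$, which gives the last claim.
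\end{proof}

Let $F_d\subset H^\bullet(M_\sigma)$ be the span of the monomials in tautological classes having at most $d$ factors $\kappa_j$. By Lemma \ref{lem:wt}, it does not depend on $\xi$, and
\[
F_dH^{2i}\subset W_{2i+2d}H^{2i}.
\]

\begin{lemma}\label{lem:span}
If $\xi_I=d$, the restriction $F_d\to H^\bullet(U_\xi)$ is surjective.
\end{lemma}

\begin{proof}
On $U_\xi$ the spaces $H^1(E(-1))$ form a vector bundle of rank $d$. By Grothendieck--Riemann--Roch, $-j!\,\kappa_j$ is the $j$th power sum of its $d$ Chern roots, shifted by our normalization. A symmetric polynomial in $d$ variables is a linear combination of products of at most $d$ power sums. The lemma now follows from Proposition \ref{prop:dR}(a).
\end{proof}

Write $\langle\HH,p_1\rangle=\sum h_{a,e}q^at^e$, where $1\in\SG$ is the identity. By \cite[Theorem 1.2.3]{HLRV}, the compactly supported $E$-polynomial of $M_\sigma$, in Hodge variables $u,v$, is $\sum h_{a,e}(uv)^{N+a-e}$. As there is no odd cohomology, $H^\bullet(M_\sigma)$ is of Hodge--Tate type. Put
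\[
m_{a,e}=\dim\gr^W_{2(N-a+e)}H^{2(N-a)}(M_\sigma).
\]
This vanishes for $e<0$, since $M_\sigma$ is smooth. By Poincar\'e duality,
\begin{equation}\label{eq:E}
\sum m_{a,e}\,q^{a-e}=\sum h_{a,e}\,q^{a-e}.
\end{equation}

Proposition \ref{prop:dR}(b) and the two lemmas give, for all $a$ and $d$,
\begin{equation}\label{eq:ineq}
\sum_{e\leq d}h_{a,e}=\dim H^{2(N-a)}(U_\xi)\leq\dim F_dH^{2(N-a)}\leq\sum_{e\leq d}m_{a,e},
\end{equation}
with equalities for large $d$. In particular $\sum_eh_{a,e}=\sum_em_{a,e}$ for each $a$. Differentiating \eqref{eq:E} at $q=1$, we conclude that $\sum e\,h_{a,e}=\sum e\,m_{a,e}$. On the other hand, summation by parts gives
\[
\sum_a\sum_{d\geq0}\Bigl(\sum_{e\leq d}m_{a,e}-\sum_{e\leq d}h_{a,e}\Bigr)=\sum_{a,e}e\,(h_{a,e}-m_{a,e})=0.
\]
Every term on the left is nonnegative. So all the inequalities in \eqref{eq:ineq} are equalities. This proves Theorem \ref{thm:weights}, and shows that $F_dH^{2i}=W_{2i+2d}H^{2i}$.

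We also need the action of $\SG$. For each $\xi$, there is an action on the ring $H^\bullet(M_\sigma)$ permuting the $x_\alpha$ and fixing the classes $\kappa_j$ defined by $\xi$. For large $\xi_I$ this is Proposition \ref{prop:dR}(a). In general we add a large integer to the first row of $\xi$, which changes $\kappa_j$ by a symmetric polynomial in the $x_\alpha$. These actions preserve $F$, and by Lemma \ref{lem:wt} they all induce the same action on $\gr^F$. The isomorphism $F_d\simeq H^\bullet(U_\xi)$ is equivariant for the action defined by $\xi$. Hence Proposition \ref{prop:dR}(b) gives
\begin{equation}\label{eq:equiv}
\sum_{a,e}\Fr\bigl(\gr^W_{2(N+a-e)}H_c^{2(N+a)}(M_\sigma)\otimes\sgn\bigr)\,q^at^e=\HH .
\end{equation}

\section{Springer theory.}
It remains to pass to arbitrary classes. For any generic $\sigma$, let $M_\sigma$ be the variety of tuples $(g_i)$ with product $1$, together with $g_i$-stable full flags on whose graded pieces $g_i$ acts by the $i$th row of $\sigma$, modulo $\PGL_n$. For regular $\sigma$ this is the previous definition. These varieties form a family $\phi$ over the space of generic tuples. Let $\SG_\sigma\subset\SG$ be the stabilizer of $\sigma$.

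Given $\sigma$, choose a logarithm $\xi$ with large $\xi_I$, having equal entries wherever a row of $\sigma$ has equal entries. Near $\xi$, no two entries in a row differ by a nonzero integer. So the Riemann--Hilbert correspondence identifies $\phi$ near $\sigma$ with the family $f|_{z=1}$ near $\xi$, and this identification is $\SG_\sigma$-equivariant over the regular locus.

By Proposition \ref{prop:dR}(a), the sheaves $R^i\phi_!\Q$ are therefore local systems. They underlie mixed Hodge modules, so their weight filtrations and Hodge numbers are locally constant. The Springer action of $\SG_\sigma$ on $H_c^\bullet(M_\sigma)$ is obtained by extension from the regular locus. So it is the restriction of the action of Section \ref{sec:weight} at a nearby regular point. Thus $\gr^WH_c^\bullet(M_\sigma)$ is even and of Hodge--Tate type, and as a representation of $\SG_\sigma$ it is the restriction of the one in \eqref{eq:equiv}.

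Let $\cC^{\mathrm{reg}}$ be the tuple of classes with eigenvalues $\sigma$ and one Jordan block for each eigenvalue. Forgetting the flags gives a map $M_\sigma\to M_{\cC^{\mathrm{reg}}}$. It is the pullback of a product of Springer resolutions along the map
\[
M_{\cC^{\mathrm{reg}}}\to\prod_i\overline{C_i^{\mathrm{reg}}}/G,
\]
taken locally over the source, and the latter map is smooth because all our tuples $(g_i)$ are irreducible. The Springer decomposition \cite{BM} now gives
\[
H_c^j(M_\sigma)=\bigoplus_\cC\rho_\cC\otimes IH_c^{j-2r}(M_\cC)(-r),\qquad r=N-N_\cC .
\]
Here $\cC$ runs over the tuples of classes with eigenvalues $\sigma$, and $\rho_\cC$ is the corresponding irreducible representation of $\SG_\sigma$. It satisfies
\[
\Fr\bigl(\operatorname{Ind}_{\SG_\sigma}^{\SG}(\rho_\cC\otimes\sgn)\bigr)=s_\cC .
\]
Pairing \eqref{eq:equiv} with $s_\cC$ and using Frobenius reciprocity proves Theorem \ref{thm:main}.

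\end{document}
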